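\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\al}{\alpha}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{center}
{\LARGE Effective mass of the dissipative rotor}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent\textbf{Abstract}. The quantum rotor with Ohmic dissipation, which models the single-electron box, is a polaron whose retarded interaction decays as $t^{-2}$. Using the relation between the effective mass and the diffusion constant of the path measure, we prove that the effective mass is finite at every coupling $\al$ and equals $\exp(\pi^2\al+o(\al))$ at strong coupling. The same exponent governs the whole energy-momentum relation. The bounds are uniform as the time step of the path integral tends to zero. For the classical XY chain with inverse-square interaction we obtain the same asymptotics for the susceptibility, as predicted by Kosterlitz's renormalization group, and we find the limit shape of the two-point function.

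\section{Introduction}\label{sec1}

The dissipative rotor is a quantum particle on a ring whose position vector is coupled linearly to an Ohmic heat bath. Following Ambegaokar, Eckern and Sch\"on \cite{AES}, it is also the standard model of a metallic island attached to a lead by a tunnel junction. The physics is reviewed in \cite{SZ90}. With the angle $x$ lifted to the real line, the formal Hamiltonian is
\begin{equation}\label{H}
H=\tfrac12p^2+\sum_{k=\pm1}\int_0^\infty\!\dd\omega\,\Big(\omega\,a_k^*(\omega)a_k(\omega)+\sqrt{\tfrac{\al\omega}2}\big(\e^{\ii kx}a_k(\omega)+\e^{-\ii kx}a_k^*(\omega)\big)\Big).
\end{equation}
This is a translation invariant polaron whose bosons carry momentum $\pm1$ and may have arbitrarily small energy. The lowest energy $E(P)$ at total momentum $P$ therefore has period one. The effective mass is defined by
\begin{equation}
(m_{\rm eff})^{-1}=E''(0).
\end{equation}
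For the island, $P$ is the gate charge, $2\pi^2\al$ is the tunnel conductance in units of $e^2/h$, and $(m_{\rm eff})^{-1}$ is the ratio of the effective to the bare charging energy. We give meaning to these quantities through the usual time-sliced path integral, see Section~\ref{sec2}.

The central question about this model is how much of the Coulomb blockade, that is, of the dependence of $E$ on $P$, survives at large conductance. Instanton calculus \cite{Ko87,PZ91} and the renormalization group \cite{K76,HZ97} predict
\begin{equation}\label{mass}
m_{\rm eff}=\e^{\pi^2\al+o(\al)},\qquad\al\to\infty .
\end{equation}
See \cite{LW06} for refined predictions and a comparison with simulations. The effect is invisible at every order of the expansion in $1/\al$, and we know of no earlier proof.

Our point of departure is the idea of Dybalski and Spohn \cite{DS20}, see also \cite{S87}, to obtain information on $E$ from the identity
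\begin{equation}\label{key}
(m_{\rm eff})^{-1}=\sigma^2,
\end{equation}
where $\sigma^2$ is the diffusion constant of the path measure. For the rotor, diffusion takes place through rare full turns around the ring. We estimate their frequency from both sides and obtain \eqref{mass} in the stronger form
\begin{equation}\label{band}
E(P)-E(0)=\e^{-\pi^2\al+o(\al)}\sin^2(\pi P),\qquad\text{uniformly in }P.
\end{equation}
At every $\al$ we show that $E(P)-E(0)\ge c(\al)\sin^2(\pi P)$ with $c(\al)>0$. We do not determine the power of $\al$ which is expected in front of the exponential.

A second problem enters through the proof. The path measure is a classical XY chain with interaction $\al/r^2$. According to Kosterlitz \cite{K76} this chain is asymptotically free, so that its susceptibility should satisfy
\begin{equation}\label{chi}
\chi=\e^{\pi^2\al+o(\al)} .
\end{equation}
We prove \eqref{chi}, and we show that the average of the spins over a length $y$ has squared modulus close to $1-(\log y)/(\pi^2\al)$. This explains why \eqref{mass} and \eqref{chi} have the same exponent. A turn of duration $y$ costs $\pi^2\al$ times the squared modulus, so its probability is about $y\,\e^{-\pi^2\al}$. Turns on all scales up to $\e^{\pi^2\al}$ thus occur at the same rate per unit time, and all these scales have to be controlled.

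Section~\ref{sec2} introduces the path measure, reviews earlier results and collects the tools. The lower bound on $E(P)-E(0)$ is proved in Section~\ref{sec3}. Section~\ref{sec4} treats the XY chain, and Section~\ref{sec5} completes the proof of \eqref{mass} and \eqref{band}. Two estimates are deferred to appendices.

\section{Path measure and diffusion constant}\label{sec2}

Integrating out the bosons in \eqref{H} leaves a Brownian motion with the retarded interaction $\al\cos(x)/t^2$. We choose the time step $1/K$ and the inverse temperature $L/K$, where $L$ is always an even integer. A path is a sequence $\vp:\Z\to\R$ with $\vp_0\in[0,2\pi)$ and $\vp_{x+L}=\vp_x+X$ for some $X\in2\pi\Z$. We write $S_x=\e^{\ii\vp_x}$ and $\eta_x=\vp_{x+1}-\vp_x$. The expectation $\av\cdot_L$ is defined by summing over $X$ and integrating over $\vp_0,\dots,\vp_{L-1}$ with the normalized weight $\e^{-\mathcal H}$, where
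\begin{gather}
\mathcal H=\frac K2\sum_{0\le x<L}\eta_x^2-\sum_{0\le x<x'<L}J_L(x'-x)\cos(\vp_x-\vp_{x'}),\label{action}\\
J_L(r)=\sum_{n\in\Z}\frac{\al}{(r+nL)^2}=\frac{\al\,\pi^2}{L^2\sin^2(\pi r/L)} .\nonumber
\end{gather}
This is the time-sliced action of \cite{AES}. The free energy at momentum $P$, measured from its value at $P=0$, and the diffusion constant are
\begin{equation}\label{EL}
E_L(P)=-\frac KL\log\av{\e^{\ii PX}}_L,\qquad \sigma_L^2=\frac KL\av{X^2}_L=E_L''(0).
\end{equation}
The last equality is \eqref{key} at positive temperature. Our bounds on $E_L$ hold for all $P$ once $L\ge L_0(\al,K)$, with constants independent of $K$. They therefore hold for every limit point as $L\to\infty$ and then $K\to\infty$, whether $P\to0$ is taken before or after these limits. This is the meaning of \eqref{mass} and \eqref{band}. We do not discuss the uniqueness of the limit points.

For the spins $S_x$ alone, the first term of \eqref{action} amounts to a nearest-neighbour Villain weight. In statements about the spins we also allow $K=0$, meaning that this weight is absent. This is the plain inverse-square XY chain at inverse temperature $\al$.

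Let us recall what is known. For the Fr\"ohlich polaron the shape of $E$ is studied in \cite{P22}, and the strong coupling asymptotics of the mass is completed in \cite{B24}. The arguments of \cite{DS20} and the recent lower bound on $E(P)$ in \cite{P26} use a spectral gap, which \eqref{H} does not have. The central limit theorem of \cite{M19} for bounded interactions requires a decay $t^{-2-\delta}$. For the inverse-square XY chain, Simon \cite{Si81} proved the absence of long-range order, and bounds of McBryan--Spencer type on the correlations are given in \cite{MMR}. Spohn and Zwerger \cite{SZ99} showed that the two-point function decays like the interaction whenever $\chi<\infty$. The infrared bound of \cite{FILS} yields a lower bound on $\chi$ with half of the exponent in \eqref{chi}. For a different asymptotically free model, the two-dimensional $O(4)$ model, exact mass asymptotics are the subject of the recent preprint \cite{O26}.

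By a \emph{limit state} $\av\cdot$, with probability $\PP$, we mean a local weak limit of $\av\cdot_L$ along a sequence $L\to\infty$. Passing to a subsequence, we assume that the limit exists for all positive couplings in $\al+\Z$. We set
\[
G(r)=\av{\cos(\vp_r-\vp_0)},\qquad\chi=\sum_{r\in\Z}G(r),\qquad S(f)=\sum_{x\in\Z}f_xS_x .
\]
A real sequence $f$ is called \emph{neutral} if $f_x=O(x^{-2})$ and $\sum_xf_x=0$. For such $f$, with $\hat f(k)=\sum_xf_x\e^{\ii kx}$, we put
\[
v(f)=\int_{-\pi}^\pi\frac{\dd k}{2\pi}\frac{|\hat f(k)|^2}{A(k)},\qquad A(k)=2\al\sum_{r\ge1}\frac{1-\cos kr}{r^2}=\pi\al|k|\Big(1-\frac{|k|}{2\pi}\Big).
\]
The letters $c,C$ denote positive absolute constants. The symbol $o(\cdot)$ refers to $\al\to\infty$. It is uniform in $K$, in the limit state, and in all positions and scales in the stated ranges.

\begin{lemma}\label{tools}
The following properties hold.
\begin{enumerate}
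\item If $J_L$ is replaced by arbitrary non-negative pair couplings, $\av{\cos(\vp_x-\vp_{x'})}_L$ is non-decreasing in each of them.
\item $\av{|S(g)|^4}\le2\av{|S(g)|^2}^2$ for finitely supported $g\ge0$.
\item $\av\cdot_L$ is reflection positive for reflections in sites and in midpoints of bonds. Consequently $G(r)=\int_{[0,1]}\lambda^{|r|}\mu(\dd\lambda)$ for a probability measure $\mu$.
\item $\av{\exp(\Re S(f)+\Im S(f'))}\le\exp(\frac12v(f)+\frac12v(f'))$ for neutral $f,f'$.
\item Let $F=\sum_{a,b}c_{ab}\sin(\vp_b-\vp_a)$ with real summable $c_{ab}$, and let $\theta\in\ell^2(\Z)$ be real. Then
\begin{gather*}
\Big(\sum_{a,b}c_{ab}(\theta_b-\theta_a)G(b-a)\Big)^2\le\av{F^2}\,D(\theta),\\
D(\theta)=K\|\theta_{\cdot+1}-\theta\|^2+\al\sum_{r\ge1}\frac{G(r)}{r^2}\|\theta_{\cdot+r}-\theta\|^2 .
\end{gather*}
\item $\av{\e^{t(\vp_r-\vp_0)}}_L\le\e^{t^2r/2K}$ for $K>0$, $0\le r\le L$ and $t\in\R$.
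\end{enumerate}
\end{lemma}

All of these are standard, and we indicate the sources. For XY ferromagnets, part~1 is Ginibre's inequality \cite{G70}. Part~2 follows by rotation invariance from the negative correlation of $(\Re S(g))^2$ and $(\Im S(g))^2$ \cite{D76,KPV}. Both extend to a Villain bond, which is the limit of $n$ XY bonds of strength $nK$ in series, cf.\ \cite{AHPS}. Parts 3 and 4 are the reflection positivity and Gaussian domination of \cite{FILS}. They apply because $J_L(r)$ is a positive mixture of the functions $\e^{-sr}+\e^{-s(L-r)}$ and the Villain weight is positive definite. In the proof of part~4 only the spins in the $J_L$-term are shifted. Part~5 is Mermin's inequality \cite{Me67}. With $\partial=\sum_x\theta_x\partial_{\vp_x}$ one has $\av{\partial F}_L=\av{F\partial\mathcal H}_L$ and $\av{(\partial\mathcal H)^2}_L=\av{\partial^2\mathcal H}_L$. The Schwarz inequality and $L\to\infty$ give the claim for finitely supported $\theta$, and then by continuity for $\theta\in\ell^2$. For part~6, view the $\eta_x$ as independent Gaussians of variance $1/K$. The interaction and the constraint $X\in2\pi\Z$ weight them with a positive combination of functions $\e^{\ii n\cdot\eta}$, and the bound holds term by term.

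Part~6 guarantees that limit states exist and that the moments of $\vp_r-\vp_0$ converge. Part~4 gives
\begin{equation}\label{moments}
\av{|S(f)|^p}^{1/p}\le C\sqrt{p\,v(f)}\quad(p\ge1),\qquad\PP(|S(f)|\ge t)\le4\e^{-t^2/4v(f)} .
\end{equation}
Suppose next that neutral sequences $f_i$ have a trace class Gram matrix $T$ with respect to the quadratic form $v$. Averaging part~4 over Gaussian linear combinations of the $f_i$, we find for $0\le2\lambda\|T\|<1$
\begin{equation}\label{quad}
\log\av{\e^{\lambda\sum_i(\Re S(f_i))^2}}\le\frac{\lambda\Tr T}{1-2\lambda\|T\|},\qquad
\log\av{\e^{\lambda\sum_i|S(f_i)|^2}}\le\frac{2\lambda\Tr T}{1-2\lambda\|T\|}.
\end{equation}

In \cite{DS20} the passage from the diffusion constant to $E$ rests on the gap. The following proposition takes its place.

\begin{proposition}\label{link}
Let $K>0$ and $1\le\ell\le L/2$. Then $\av{\e^{\ii PX}}_L>0$ for all $P$, and
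\[
E_L(P)\le\tfrac12\sigma_L^2\operatorname{dist}(P,\Z)^2,\qquad\sigma_L^2\le\frac K\ell\av{(\vp_\ell-\vp_0)^2}_L .
\]
\end{proposition}

\begin{proof}
The first part adapts an inequality of Regev and Stephens-Davidowitz for Gaussians on lattices \cite{RS17}. Put $z(P)=\av{\e^{\ii PX}}_L$, which is real. Write two independent copies of $(\eta_0,\dots,\eta_{L-1})$ as $\omega-\omega'$ and $\omega+\omega'$. Then $\sum_x\omega_x$ and $\sum_x\omega'_x$ lie both in $2\pi\Z$ or both in $\pi+2\pi\Z$. In each of these two sectors the joint weight is proportional to
\[
\exp\Big(-K|\omega|^2-K|\omega'|^2+2\sum_{x<x'}J_L(x'-x)\cos\omega_{xx'}\cos\omega'_{xx'}\Big),\qquad\omega_{xx'}=\sum_{x\le j<x'}\omega_j ,
\]
which is a positive semidefinite kernel in $(\omega,\omega')$. Let $(\cdot\,,\cdot)$ be the associated sesquilinear form and $e_s(\omega)=\exp(\ii s\sum_x\omega_x)$. Then $z(P)z(P')=(e_{P+P'},e_{P-P'})$. The Schwarz inequality for $(e_{2P},e_0)$ reads $z(P)^4\le z(2P)$. Hence
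\[
z(P)\ge\lim_{n\to\infty}z(2^{-n}P)^{4^n}=\exp(-\tfrac12P^2\av{X^2}_L).
\]
Since $z$ has period one, the first bound follows.

For $0<r<L$ there is a reflection which maps $\eta_0$ to $-\eta_r$. Hence $\av{\eta_0\eta_r}_L\le0$, a fact familiar for topological charge densities \cite{Se02}. Therefore
\[
\frac{\av{X^2}_L}L=\sum_{r\bmod L}\av{\eta_0\eta_r}_L\le\sum_{|r|<\ell}\Big(1-\frac{|r|}\ell\Big)\av{\eta_0\eta_r}_L=\frac{\av{(\vp_\ell-\vp_0)^2}_L}\ell .\qedhere
\]
\end{proof}

\section{The rotor at arbitrary coupling}\label{sec3}

We first show that the Coulomb blockade is never destroyed. The proof inserts Korshunov's instanton \cite{Ko87} with both signs, in the manner of Pfister's proof of the Mermin--Wagner theorem \cite{Pf81}.

\begin{theorem}\label{lower}
For every $\al>0$ there is $c(\al)>0$ such that, for $K\ge1$, all sufficiently large $L$ and all $P$,
\[
E_L(P)\ge c(\al)\sin^2(\pi P).
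\]
One can take $c(\al)=\e^{-\pi^2\al-o(\al)}$.
\end{theorem}

\begin{proof}
\emph{The instanton.} The functional
\[
I(\vartheta)=\frac12\iint\dd t\,\dd t'\,\frac{1-\cos(\vartheta(t)-\vartheta(t'))}{(t-t')^2}=\frac14\iint\dd t\,\dd t'\,\frac{|\e^{\ii\vartheta(t)}-\e^{\ii\vartheta(t')}|^2}{(t-t')^2}
\]
is invariant under translations and dilations. For $\vartheta(t)=\pi+2\arctan t$ the last integrand is $4(1+t^2)^{-1}(1+t'^2)^{-1}$, so $I=\pi^2$. Cutting off the tails far out changes $\e^{\ii\vartheta}$ arbitrarily little in $H^1(\R)$. Given $\delta>0$, we can thus fix a smooth $\vartheta$ with $\vartheta=0$ on $(-\infty,0]$, $\vartheta=2\pi$ on $[1,\infty)$ and $I(\vartheta)\le\pi^2+\delta$. Put $\rho=\lceil K(1+\al)\rceil$, $\theta_x=\vartheta(x/\rho)$ and
\[
s=\frac K2\sum_x(\theta_{x+1}-\theta_x)^2+\sum_{0\le x<x'<L}J_L(x'-x)\big(1-\cos(\theta_x-\theta_{x'})\big).
\]
The first term is at most $\|\vartheta'\|_\infty^2$. As $L\to\infty$, the second tends to $\al$ times a Riemann sum of mesh $1/\rho$ for $I(\vartheta)$. For large $L$, therefore, $s$ is bounded by a constant depending only on $\vartheta$ and $\al$, and $s\le(\pi^2+2\delta)\al$ if $\al$ is large.

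\emph{One block.} Let $M=\lceil20(1+\sqrt\al)\rceil$, $n=\lfloor L/M\rho\rfloor$ and $B_i=iM\rho+\{1,\dots,\rho\}$ for $0\le i<n$. We condition on the spins outside the blocks and on the increments along the bonds which touch no block. Then $X=\text{const}+\sum_iX_i$, where $X_i$ is the sum of the increments along the bonds touching $B_i$. Each $X_i$ takes values in a fixed coset of $2\pi\Z$. The conditional law is proportional to $\prod_{i<j}\e^{U_{ij}}\bigotimes_i\nu_i$. Here $U_{ij}$ is the interaction between $B_i$ and $B_j$, and the probability measure $\nu_i$ contains all other terms involving $B_i$.

Adding $\pm\theta_{\cdot-iM\rho}$ to $\vp$ changes only the variables of $B_i$, preserves the reference measure, and changes $X_i$ by $\pm2\pi$. Since
\[
\cos(a+b)+\cos(a-b)\ge2\cos a-2(1-\cos b),
\]
the geometric mean of the densities of $\nu_i$ at the two shifted configurations is at least $\e^{-s}$ times the density at the original one. Let $(\pi_m)_{m\in\Z}$ be the law of $X_i$ under $\nu_i$. The Schwarz inequality gives $\pi_{m+1}\pi_{m-1}\ge\e^{-2s}\pi_m^2$. So every $\pi_m$ has a neighbour of size at least $\e^{-s}\pi_m$, and $\sum_m\min(\pi_m,\pi_{m+1})\ge\frac12\e^{-s}$. Consequently
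\begin{align*}
|\nu_i(\e^{\ii PX_i})|&\le\tfrac12\sum_m|\pi_m+\e^{2\pi\ii P}\pi_{m+1}|\\
&\le1-(1-|\cos\pi P|)\sum_m\min(\pi_m,\pi_{m+1})\le\e^{-a},\qquad a=\tfrac14\e^{-s}\sin^2(\pi P).
\end{align*}

\emph{Decoupling.} Let $|i-j|$ denote the distance modulo $n$. Then
\[
|U_{ij}|\le\eps_{ij}:=\pi^2\al M^{-2}|i-j|^{-2},\qquad\sum_{j\ne i}\eps_{ij}\le\tfrac1{10}.
\]
As in the random cluster representation, write $\e^{U_{ij}}=\e^{-\eps_{ij}}+(\e^{U_{ij}}-\e^{-\eps_{ij}})$ and call the pair $ij$ open if the second term is chosen. Given the path, pairs are open independently, with probabilities at most $2\eps_{ij}$. Given the set of open pairs, a block which belongs to none of them has law $\nu_i$ and is independent of the rest. If $N$ pairs are open, there are at least $n-2N$ such blocks. Using $\e^{2a}-1\le3a$, we get
\[
\av{\e^{\ii PX}}_L\le\mathbb E\,\e^{-a(n-2N)}\le\exp\Big(-an+3a\sum_{i<j}2\eps_{ij}\Big)\le\e^{-an/2}.
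\]
For large $L$ we have $Kn/L\ge1/(4M(1+\al))$. Since $\delta$ was arbitrary, both claims follow.
\end{proof}

\section{The inverse-square XY chain}\label{sec4}

In this section $K\ge0$ is arbitrary and $\ell_0=1+K$ is the microscopic length. We write $\log_+=\max(\log,0)$.

\begin{theorem}\label{XY}
In every limit state, $\chi<\infty$ for all $\al>0$. As $\al\to\infty$,
\begin{align}
G(r)&=\Big(1-\frac{\log_+(r/\ell_0)}{\pi^2\al}\Big)_++o(1)\quad\text{uniformly in }r\ge1,\label{profile}\\
\chi&=\ell_0\,\e^{\pi^2\al+o(\al)}.\label{susc}
\end{align}
\end{theorem}

We claim no novelty for the mere finiteness of $\chi$, which one can also get from any power-law bound on $G$ and the Lieb--Simon inequality. The content of the theorem lies in \eqref{profile} and \eqref{susc}.

The idea is as follows. Gaussian domination allows both components of a block spin to fluctuate like a free field. We show that the radial component is frozen and that the tangential one saturates the bound. The proof is preceded by three auxiliary results.

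For $y>0$ we use the discrete Poisson kernel
\[
p_y(x)=\int_{-\pi}^\pi\frac{\dd k}{2\pi}\,\e^{\ii kx-y|k|}=\frac{y\,(1-(-1)^x\e^{-\pi y})}{\pi(y^2+x^2)} .
\]
These are probability distributions on $\Z$ with $p_y*p_{y'}=p_{y+y'}$ and $p_y\le1/\pi y$. We define
\[
m_y=p_y*S,\qquad u(y)=\av{|m_y(0)|^2},\qquad\Delta(y)=u(y)-u_-(y),
\]
where $u_-$ is the function $u$ at coupling $\al-1$. By part~1 of Lemma~\ref{tools}, $\Delta\ge0$.

By parts 3 and 4, the spectral measure of $G$ consists of a possible atom at zero and a density $\hat G(k)\le C/(\al|k|)$ which is non-increasing in $|k|$. Since $u(y)$ is the integral of $\e^{-2y|k|}$ against this measure, $u$ is continuous and non-increasing, and
\begin{equation}\label{slow}
|u(y)-u(y')|\le\frac C\al\Big|\log\frac y{y'}\Big|,\qquad|G(r)-u(y)|\le\frac C\al\Big(1+\Big|\log\frac{1+|r|}y\Big|\Big).
\end{equation}
For the second bound, replace $\cos kr$ by the indicator of $|k|\le1/(1+|r|)$. The error is $O(1/\al)$. On the complementary region this follows from the second mean value theorem, as $\hat G$ is monotone.

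Put $y'=y/\al^2$ and
\begin{equation}\label{Qq}
\begin{aligned}
Q_y(x)&=\sum_{x'}p_{y-y'}(x-x')\,|m_{y'}(x')|^2=|m_y(x)|^2+q_y(x),\\
q_y(x)&=\sum_{x'}p_{y-y'}(x-x')\,|m_{y'}(x')-m_y(x)|^2 .
\end{aligned}
\end{equation}

\begin{lemma}\label{rigid}
For $\al\ge2$, $y>0$ and $t\ge0$,
\begin{align}
\PP\big(Q_y(x)\le u_-(y')-t\big)&\le\e^{-\al^2t/2},\label{tail}\\
\big\langle\big||m_y(x)|^2-u(y)\big|\big\rangle&\le2\Delta(y')+C\al^{-1}\log\al .\label{conc}
\end{align}
\end{lemma}

\begin{proof}
We have $Q:=Q_y(x)=\sum_{a,b}c_{ab}\cos(\vp_a-\vp_b)$, where for $a\ne b$
\[
0\le c_{ab}\le\|p_{y-y'}\|_\infty\,p_{2y'}(a-b)\le\frac8{\pi^2\al^2(a-b)^2}.
\]
On the torus the first inequality holds for the periodized kernels. Let $\lambda=\al^2/2$. Since $8/\pi^2<1$, for large $L$ the pair couplings of $\lambda Q$ are at most $J_L/\al$. For $0\le\lambda'\le\lambda$, the measure tilted by $\e^{-\lambda'Q}$ therefore has couplings at least as large as those of the model at $\al-1$. By Ginibre's inequality its mean of $Q$ is at least the mean in that model. Integrating over $\lambda'$ and letting $L\to\infty$, we obtain $\av{\e^{-\lambda Q}}\le\e^{-\lambda u_-(y')}$. This implies \eqref{tail}.

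Since $\av Q=u(y')$, it follows that
\[
\av{|Q-u(y')|}=2\av{(u(y')-Q)_+}\le2\Delta(y')+4\al^{-2}.
\]
Finally, $q_y\ge0$ and $\av{q_y(x)}=u(y')-u(y)\le C\al^{-1}\log\al$ by \eqref{slow}. This gives \eqref{conc}.
\end{proof}

\begin{lemma}\label{onescale}
Fix $\eps>0$. Uniformly in those $y\ge\al^3\ell_0$ for which
\begin{equation}\label{good}
u(y)\ge\eps\quad\text{and}\quad\Delta(y/\al^2)+\Delta(2y/\al^2)\le\al^{-2/3},
\end{equation}
one has
\[
\av{|m_y(0)-m_{2y}(0)|^2}=\frac{\gamma+o(1)}{\pi^2\al},\qquad\gamma=\int_0^\infty\frac{\dd k}k(\e^{-k}-\e^{-2k})^2=\log\frac98 .
\]
\end{lemma}

\begin{proof}
Let $f=p_y-p_{2y}$, $\zeta_x=m_y(x)-m_{2y}(x)$, $m=m_{2y}(0)$ and $u=u(y)$. Then $v(f)=(\gamma+o(1))/\pi^2\al$, and $\sqrt\al\,\zeta_x$ is bounded in $L^4$ by \eqref{moments}. By \eqref{conc} and \eqref{slow}, both $|m_y(x)|^2$ and $|m_{2y}(x)|^2$ differ from $u$ by $O(\al^{-2/3})$ in $L^1$. Being bounded, they differ from $u$ by $o(1)$ in $L^2$.

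\emph{Lower bound.} We apply part~5 of Lemma~\ref{tools} to $F=\Im(\bar m\zeta_0)$ and $\theta=\int_y^{2y}\dd s\,p_s$. Then $\hat\theta=\hat f/|k|$, $0\le\theta\le1$, and
\[
\sum_xf_x\theta_x=\frac\gamma\pi+o(1),\qquad\int_{-\pi}^\pi\frac{\dd k}{2\pi}A|\hat\theta|^2\le\al\gamma,\qquad\|\theta_{\cdot+r}-\theta\|^2\le C\min\Big(\frac{r^2}y,y\Big).
\]
We replace $G$ by $u$, estimate the errors by \eqref{slow}, and use $K\le y$. This gives
\[
\sum_{a,b}p_{2y}(a)f_b(\theta_b-\theta_a)G(b-a)=\frac{u\gamma}\pi+o(1),\qquad D(\theta)\le u\al\gamma+C .
\]
Hence $\av{F^2}\ge(u\gamma-o(1))/\pi^2\al$. On the other hand,
\[
\av{F^2}\le\av{|m|^2|\zeta_0|^2}=u\av{|\zeta_0|^2}+o(1/\al).
\]
Dividing by $u\ge\eps$ proves the lower bound.

\emph{Upper bound.} Let $n=\lceil\al y\rceil$. For a complex number $e$ of modulus one set
\[
B_e=\frac1n\sum_{x=1}^n(\Re\bar e\zeta_x)^2,\qquad B_*=\max_eB_e .
\]
The corresponding Gram matrix has trace $v(f)$ and norm at most $n^{-1}\sup_k|\hat f|^2/A\le C/\al^2$. With $\lambda=\al^{3/2}$, rotation invariance and \eqref{quad} give $\log\av{\e^{\lambda B_e}}\le(1+o(1))\lambda v(f)$ for every deterministic $e$. If $e$ is within an angle $1/\al$ of a maximizer, then $B_e\ge B_*\cos^2(1/\al)$. Averaging over $e$ and using Jensen's inequality, we find
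\[
\lambda\cos^2(1/\al)\av{B_*}\le(1+o(1))\lambda v(f)+\log(\pi\al).
\]
As $\lambda v(f)$ is of order $\sqrt\al$, this means that $\av{B_*}\le(1+o(1))v(f)$.

Now let $e$ be the direction of $m$, chosen arbitrarily if $m=0$. Then
\[
\av{|\zeta_0|^2}=\av{B_e+B_{\ii e}}\le\av{B_e}+\av{B_*},
\]
and it remains to show that $\av{B_e}=o(1/\al)$. We have
\[
2\Re(\bar m\zeta_x)=|m_y(x)|^2-|m_{2y}(x)|^2-|\zeta_x|^2+2\Re\big(\overline{(m-m_{2y}(x))}\,\zeta_x\big).
\]
For $1\le x\le n$, \eqref{moments} gives $\av{|m-m_{2y}(x)|^2}\le C\al^{-1}\log\al$. So the right side is $O(\al^{-2/3})$ in $L^1$. Also $|m|^2\ge\eps/2$ with probability $1-o(1)$. Thus $\sqrt\al\,\Re(\bar e\zeta_x)$ tends to zero in probability, uniformly in $x$. It is bounded in $L^4$, so it tends to zero in $L^2$.
\end{proof}

The third result says that correlations become summable soon after the block spins have become short. It is proved in Appendix~\ref{appA}.

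\begin{proposition}\label{criterion}
Let $\al>0$, $n\ge1$ and $h_n=\av{|n^{-1}(S_1+\dots+S_n)|^2}$. Then
\[
\al\chi\le Cn\exp\big(C(\al h_n+K/n)\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{XY}]
Proposition~\ref{criterion} shows that $\chi<\infty$. We next prove
\begin{equation}\label{uprofile}
u(y)=\Big(1-\frac{\log_+(y/\ell_0)}{\pi^2\al}\Big)_++o(1)\quad\text{uniformly in }y>0,
\end{equation}
which implies \eqref{profile} by \eqref{slow}. Assume first that
\begin{equation}\label{regular}
\int_{\ell_0}^{\ell_0\e^{11\al}}\frac{\dd y}y\,\Delta(y)\le14\,\al^{1/4}.
\end{equation}

Put $y_1=\al^3\ell_0$. Part~6 of Lemma~\ref{tools} gives $G(\lfloor K/\al\rfloor)\ge1-1/\al$, which is trivial for $K=0$. So $u(y_1)=1-o(1)$ by \eqref{slow}, and \eqref{uprofile} holds for $y\le y_1$. Fix $\eps\in(0,1)$ and let $y_2\in[y_1,\ell_0\e^{10\al}]$ satisfy $u(y_2)\ge\eps$. From
\[
\av{|m_y(0)-m_{2y}(0)|^2}=u(y)-2u(3y/2)+u(2y),\qquad2\log\tfrac32-\log2=\gamma,
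\]
and \eqref{slow} we obtain
\[
\int_{y_1}^{y_2}\frac{\dd y}y\,\av{|m_y(0)-m_{2y}(0)|^2}=\gamma\big(u(y_1)-u(y_2)\big)+O(1/\al).
\]
The integrand is always $O(1/\al)$. By \eqref{regular}, condition \eqref{good} fails only on a subset of $[y_1,y_2]$ of $\dd y/y$-measure $O(\al^{11/12})$. Lemma~\ref{onescale} therefore gives
\[
u(y_2)=1-\frac{\log(y_2/\ell_0)}{\pi^2\al}+o(1).
\]
Since $10>\pi^2$, the function $u$ reaches the value $\eps$ at a point where $\log(y/\ell_0)=(1-\eps+o(1))\pi^2\al$. Beyond this point $u$ and the claimed profile both lie in $[0,\eps+o(1)]$. As $\eps$ is arbitrary, \eqref{uprofile} holds under the assumption \eqref{regular}.

To remove the assumption, note that the sum of $\Delta(y)$ over consecutive couplings in $\al+\Z$ telescopes and is at most one. We integrate this over $[\ell_0,\ell_0\e^{12\al}]$ with respect to $\dd y/y$. For large $\al$, each of the intervals $[\al-\al^{3/4},\al]$ and $[\al,\al+\al^{3/4}]$ thus contains a coupling $\al'\in\al+\Z$ for which \eqref{regular} holds with $\al'$ in place of $\al$. Since $u(y)$ is monotone in the coupling and $\al'/\al\to1$, \eqref{uprofile} follows in general.

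For \eqref{susc}, the monotonicity of $G$ gives $\chi\ge rG(r)$, and \eqref{profile} yields the lower bound. For $n=\lceil\ell_0\e^{\pi^2\al}\rceil$ we have $h_n\le3/\al+2G(\lceil n/\al\rceil)=o(1)$. Proposition~\ref{criterion} then yields the upper bound.
\end{proof}

\section{The rotor at strong coupling}\label{sec5}

We can now prove the main result. The condition on $K$ in it means that the time step is small, so that a turn cannot be made cheaply within a few steps.

\begin{theorem}\label{main}
For every $\delta>0$ there is $\al_0$ with the following property. If $\al\ge\al_0$ and $K\ge\al^5$, then for all sufficiently large $L$ and all $P\in\R$
\[
\e^{-(\pi^2+\delta)\al}\sin^2(\pi P)\le E_L(P)\le\e^{-(\pi^2-\delta)\al}\sin^2(\pi P).
\]
In particular, $\e^{-(\pi^2+\delta)\al}\le\sigma_L^2/2\pi^2\le\e^{-(\pi^2-\delta)\al}$.
\end{theorem}

The function $m_y(x)$ extends the spins to the upper half-plane, and each turn of the path is accounted for by a vortex of this extension. We thus need the probability that $m_y(x)$ is almost zero. Throughout this section $K\ge\al^5$ and $\xi=K\e^{\pi^2\al}$.

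\begin{lemma}\label{zero}
Let $y\ge K/\al^2$. Consider either one site $x_1$ $(\nu=1)$, or two sites with $|x_1-x_2|\ge\al y$ $(\nu=2)$. Then
\[
\PP\big(|m_y(x_i)|\le\al^{-1/4}\text{ for all }i\le\nu\big)\le\e^{o(\al)}(y/\xi)^\nu .
\]
\end{lemma}

\begin{proof}
We may assume that $y\le\xi$. By \eqref{uprofile} at coupling $\al-1$,
\[
u_-(y/\al^2)\ge\frac{\log(\xi/y)}{\pi^2\al}-o(1).
\]
We use \eqref{tail} with $t=\al^{-1/2}$. It fails with probability at most $\e^{-\al^{3/2}/2}$, which is negligible because $y/\xi\ge\e^{-10\al}$. Otherwise, by \eqref{Qq}, the event in question implies
\begin{equation}\label{qlarge}
\sum_{i\le\nu}q_y(x_i)\ge\frac{\nu\log(\xi/y)}{\pi^2\al}-o(1).
\end{equation}
The left side is a sum of terms $|S(f)|^2$ with neutral $f$. In Appendix~\ref{appB} we show that its Gram matrix $T$ satisfies
\begin{equation}\label{T}
\Tr T\le C\,\frac{\log\al}\al,\qquad\|T\|\le\frac{1+o(1)}{2\pi^2\al}.
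\end{equation}
We can therefore choose $\lambda=(1-o(1))\pi^2\al$ with $2\lambda\|T\|\le1-\al^{-1/2}$. The second bound in \eqref{quad} is then $O(\sqrt\al\log\al)$. The exponential Chebyshev inequality, applied to \eqref{qlarge}, completes the proof.
\end{proof}

\begin{proposition}\label{variance}
Let $\ell$ be the power of two in $[\xi,2\xi)$. Then $\av{(\vp_\ell-\vp_0)^2}\le\e^{o(\al)}$.
\end{proposition}

\begin{proof}
Let $y_j=(1+1/\al)^jK/\al^2$, and let $d_j$ be the largest power of two not exceeding $y_j/\al$. Then $d_{j+1}\in\{d_j,2d_j\}$, and the first index $j_*$ with $d_{j_*}=\ell$ is $O(\al^2)$.

We build a planar graph. For $0\le j\le j_*$, level $j$ consists of the points $x\in d_j\Z\cap[0,\ell]$, which carry the values $m_{y_j}(x)$. Level $-1$ has the same points as level $0$, and they carry the values $S_x$. We join neighbours within a level, and we join equal points of consecutive levels. Each face then has four or five vertices.

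To an oriented edge within level $-1$ we assign the increment of $\vp$. To any other edge we assign the angle in $[-\pi,\pi]$ between the values at its ends, antisymmetrically, and zero if one of the values vanishes. The circulation of a face is the sum of these numbers around it. Summing over all faces, we see that $\vp_\ell-\vp_0$ equals the total circulation up to the contributions of the top edge and of the two sides. These are $O(\al^2)$.

Consider a face between levels $j\ge0$ and $j+1$, with lower left corner $x$. Its circulation is at most $5\pi$ in modulus. It vanishes if $|m_{y_j}(x)|>\al^{-1/4}$ and all other values on the face are within $\al^{-1/4}$ of $m_{y_j}(x)$, since the values then lie in an open half-plane. The differences in question have the form $S(f)$ with
\[
|\hat f(k)|\le C\al^{-1}y_j|k|\e^{-y_j|k|},\qquad\text{so that}\quad v(f)\le C\al^{-3}.
\]
By \eqref{moments} they exceed $\al^{-1/4}$ with probability at most $C\e^{-c\al^{5/2}}$. By Lemma~\ref{zero}, a face thus has non-zero circulation with probability at most $\e^{o(\al)}y_j/\xi$. For two faces whose corners are at least $\al y_j$ apart, the joint probability is at most $\e^{o(\al)}(y_j/\xi)^2$. The layer contains at most $C\al\xi/y_j$ faces, and each of them has $O(\al^2)$ others within distance $\al y_j$. Hence the total circulation of the layer has second moment at most $\e^{o(\al)}$.

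A face between levels $-1$ and $0$ has circulation at most $|\vp_{x+d_0}-\vp_x|+3\pi$ in modulus. The circulation vanishes if $|\vp_{x+d_0}-\vp_x|<\frac12$ and $|m_{y_0}-S|<\frac12$ at both $x$ and $x+d_0$. Now
\[
|m_{y_0}(0)-S_0|\le\tfrac14+\sum_{|x|\le Cy_0}p_{y_0}(x)|\vp_x-\vp_0|,
\]
and $d_0\le y_0=K/\al^2$. By part~6 of Lemma~\ref{tools} and Jensen's inequality, these conditions fail with probability at most $C\e^{-c\al^2}$. The circulation therefore has $L^2$-norm at most $C\e^{-c\al^2}$. There are only $\e^{O(\al)}$ such faces, so this layer contributes $o(1)$. Adding the $L^2$-norms of the $O(\al^2)$ layers proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The lower bound is Theorem~\ref{lower}. Proposition~\ref{variance} holds uniformly over all limit states. Hence Proposition~\ref{link} gives
\[
\limsup_{L\to\infty}\sigma_L^2\le\frac K\ell\,\e^{o(\al)}\le\e^{-\pi^2\al+o(\al)} .
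\]
The upper bound on $E_L$ follows from the first inequality of Proposition~\ref{link} and from $\operatorname{dist}(P,\Z)\le\frac12|\sin\pi P|$. Letting $P\to0$ gives the statement about $\sigma_L^2$.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{criterion}}\label{appA}

Put $a_n=\al h_n+K/n$ and $N_n=K+\al\sum_{|r|<n}G(r)$. We have $nh_n=\sum_{|r|<n}(1-|r|/n)G(r)$, and $G\ge0$ is non-increasing in $|r|$. Hence
\[
na_n\le N_n\le2na_n .
\]
For $i=0,\dots,3$ let $M_i$ be the average of $S$ over $(in,(i+1)n]$, and put $Y=M_2-M_0$. We apply part~5 of Lemma~\ref{tools} to $F=\Im(\bar M_0M_2)=\Im(\bar M_0Y)$. We take $\theta$ equal to one on $[2n,3n]$, zero outside $[n,4n]$, and linear in between. Then $\|\theta_{\cdot+r}-\theta\|^2\le C\min(r^2/n,n)$, so $D(\theta)\le Ca_n$ and
\begin{equation}\label{ward}
b_n^2\le Ca_n\av{F^2},\qquad b_n:=\Re\av{\bar M_0M_2}=h_n-\tfrac12\av{|Y|^2}\ge G(3n).
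\end{equation}

We claim that
\begin{equation}\label{drop}
d:=a_n-a_{4n}\ge c\min(1,a_n).
\end{equation}
Indeed, $h_n-h_{4n}=\frac1{16}\sum_{i<j}\av{|M_i-M_j|^2}$, so that
\[
d\ge\frac\al{16}\av{|Y|^2}+\frac{3K}{4n},\qquad\al b_n\ge a_n-8d .
\]
If $d\ge a_n/16$ there is nothing to prove. Otherwise $\al b_n\ge a_n/2$. By \eqref{moments}, $\av{|Y|^8}\le C\al^{-4}$. H\"older's inequality and part~2 of Lemma~\ref{tools} then give
\[
\av{F^2}\le\av{|M_0|^4}^{1/2}\av{|Y|^2}^{1/3}\av{|Y|^8}^{1/6}\le Ch_n\,d^{1/3}/\al .
\]
Inserting this into \eqref{ward} yields $a_n^2\le Ca_n^2d^{1/3}$, which proves \eqref{drop}.

By part~2 we also have $\av{F^2}\le\av{|M_0|^2|M_2|^2}\le2h_n^2$. So \eqref{ward} gives $\al G(3n)\le Ca_n^{3/2}$, and
\begin{equation}\label{growth}
N_{16n}\le N_{4n}+24n\al G(3n)\le(1+Ca_n^{1/2})N_{4n}.
\end{equation}
By \eqref{drop} there is $n_*=4^jn$ with $j\le Ca_n+1$ and $a_{n_*}\le1$, and from there on $a_{4^in_*}\le(1-c)^i$. Iterating \eqref{growth}, we obtain $\al\chi\le CN_{4n_*}\le Cn_*$. \qed

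\section{Proof of the bounds (\ref{T})}\label{appB}

Here $y'=y/\al^2\ge\al$, and we put $w=y-y'$. By \eqref{Qq}, the Gram matrix of $q_y(0)$ has the same non-zero spectrum as the operator $T_0$ on $L^2(-\pi,\pi)$ with kernel
\[
T_0(k,k')=\frac{\e^{-y'(|k|+|k'|)}\big(\hat p_w(k-k')-\e^{-w(|k|+|k'|)}\big)}{2\pi\sqrt{A(k)A(k')}} .
\]
For two sites the corresponding operator is $T_0+UT_0U^*$, where $U$ is multiplication by $\e^{\ii k(x_2-x_1)}$. The trace bound follows from
\[
\Tr T_0=\int_{-\pi}^\pi\frac{\dd k}{2\pi}\,\frac{\e^{-2y'|k|}-\e^{-2y|k|}}{A(k)}\le C\,\frac{\log\al}\al .
\]

For the norm, introduce the operator $\tau$ on $L^2(\R)$ and the function $b$ by
\[
\tau(k,k')=\frac{\e^{-w|k-k'|}-\e^{-w(|k|+|k'|)}}{\sqrt{|k||k'|}},\qquad b(k)=\frac{\e^{-y'|k|}\,\mathbf 1_{|k|\le\pi}}{\sqrt{1-|k|/2\pi}}\le1 .
\]
The numerator of $\tau$ is the covariance of $\e^{\ii kt}$ and $\e^{\ii k't}$ for a Cauchy distributed $t$, so $\tau\ge0$ as an operator. The periodic function $\hat p_w(k-k')$ equals $\e^{-w|k-k'|}$ unless $|k-k'|>\pi$. On that part of $[-\pi,\pi]^2$ the function $|kk'|^{-1}$ is integrable and $b(k)b(k')\le2\e^{-\pi y'}$. Therefore
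\[
2\pi^2\al\,T_0=b\,\tau\,b+O(\e^{-\pi y'})\quad\text{in Hilbert--Schmidt norm.}
\]
The kernel $\tau(k,k')$ is non-negative and vanishes for $kk'<0$. For $k>0$,
\[
\int_0^\infty\dd k'\,\big(\e^{-w|k-k'|}-\e^{-w(k+k')}\big)\e^{-wk'}=k\,\e^{-wk}.
\]
The Schur test with the function $|k|^{1/2}\e^{-w|k|}$ gives $\|\tau\|\le1$. This settles the case of one site.

For two sites we use
\[
\|\tau+U\tau U^*\|\le1+\|\tau^{1/2}U\tau^{1/2}\| .
\]
A unitary dilation turns $\tau$ into the fixed operator with $w=1$. Its kernel is square integrable, so it is compact. The same dilation turns $U$ into multiplication by $\e^{\ii kt}$ with $|t|=|x_1-x_2|/w\ge\al$. These unitaries tend weakly to zero as $|t|\to\infty$. Hence $\|\tau^{1/2}U\tau^{1/2}\|=o(1)$, and \eqref{T} follows because $U$ commutes with $b$. \qed

\end{document}
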